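# Mixing for the white-forced damped wave equation up to the energy-critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the damped nonlinear wave equation in a bounded domain of $\mathbb R^3$, driven by a spatially regular white noise. For nonlinearities of any growth up to and including the quintic one, we prove that there is a unique stationary measure, which attracts all solutions at least at a stretched exponential rate. Only finitely many modes need to be forced. The rate is exponential up to cubic growth, and for all subquintic growth if the noise coefficients do not decay too fast. The main tool is a bound for the Strichartz norm of the quintic equation that is polynomial in the energy. It is new even in $\mathbb R^3$ without damping or force, where it confirms a conjecture of Tao.

## 1. Introduction

Let $D\subset\mathbb R^3$ be a bounded domain with smooth boundary. This paper concerns the equation
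$$\partial_t^2u+\gamma\partial_tu-\Delta u+f(u)=h(x)+\partial_t\zeta(t,x),\qquad u|_{\partial D}=0,\tag{1.1}$$
in the space $\mathcal H=H^1_0(D)\times L^2(D)$. Here $\gamma>0$, $h\in L^2(D)$, and
$$\zeta(t,x)=\sum_{j\ge1}b_j\beta_j(t)e_j(x),$$
where the $\beta_j$ are independent Brownian motions and the $e_j$ are the normalised Dirichlet eigenfunctions, with eigenvalues $\lambda_j$. The model nonlinearity is $f(u)=|u|^\rho u-\lambda u$ with $0<\rho\le4$ and $\lambda\in\mathbb R$. The value $\rho=4$ is energy-critical. The precise hypotheses are (2.1)–(2.4).

**Main Theorem.** *Let $\rho\le4$. If sufficiently many of the first coefficients $b_j$ are positive, then (1.1) has a unique stationary measure $\mu$, and there are $c>0$ and $\theta\in(0,1]$ such that*
$$\Big|\mathbb E\,\psi(u(t),\partial_tu(t))-\int_{\mathcal H}\psi\,d\mu\Big|\le C\exp(-ct^\theta)$$
*for every bounded Lipschitz function $\psi$ and every initial point, with $C$ depending on both. One can take $\theta=1$ if $\rho\le2$. One can also take $\theta=1$ if $\rho<4$ and the $b_j$ are bounded below by a negative power of $j$.*

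Let us place this result among the earlier ones. Barbu and Da Prato [3] obtained uniqueness of the stationary measure for $\rho<2$ under monotonicity and smallness assumptions on $f$. Martirosyan [15] removed these assumptions and proved exponential mixing for $\rho<2$. His theorem is our starting point, and it is contained in the one above. The cubic case $\rho=2$ was reached by Liu, Wei, Xiang, Zhang and Zhao [14] for bounded localised noise, and by Liu and Lu [13] for white noise on the torus. These two papers allow far more degenerate forces than we do. We know of no previous uniqueness or mixing result for (1.1) with $\rho>2$.

At $\rho=4$ the first obstacle is deterministic. Global well-posedness in bounded domains is due to Burq, Lebeau and Planchon [6], and the attractor of the damped equation was constructed by Kalantarov, Savostianov and Zelik [11]. These works do not bound the Strichartz norm in terms of the energy. Such a bound is known in $\mathbb R^3$ [1] and on the torus [18], and it is listed as an open problem for the Dirichlet condition in [16, 18].

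In $\mathbb R^3$, the best explicit bound we know of is Tao's $C(1+E)^{CE^{105/2}}$, where $E$ is the energy [20]. He tentatively conjectured a polynomial bound, which holds for radial solutions [8]. His bound grows too fast to be integrated against the exponential tail of the energy in (1.1). We prove a polynomial bound, in any smooth bounded domain and in the presence of a force (Theorem 2.1).

The proof of that bound is an induction on energy, in the general spirit of Bourgain [5], with the energy localised and measured in a varying Lorentz frame. The classical energy and dilation multipliers (see [19]) show that, at most scales around a given point, the energy travels almost radially at the speed of light. A small piece of such a stream has small energy in a suitably boosted frame. Thus one step of the induction lowers the energy by a fixed factor, at the cost of a fixed factor in the estimate. Boosts were used to normalise the momentum by Kenig and Merle [12], and we control the boundary term by the trace estimate used in [6].

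The probabilistic part combines known tools. These are the intermediate process of [15, 17], generalised couplings [7], Ball's energy method [2], and the weak Harris argument of Hairer, Mattingly and Scheutzow [9].

We do not obtain $\theta=1$ for $\rho=4$, or for $2<\rho<4$ with arbitrary coefficients $b_j$. In these cases our bound for the logarithmic growth of perturbations is superlinear in the energy. Whether the rate is exponential there remains open.

Section 2 contains the precise statements, and Section 3 proves the Strichartz bound. Sections 4 and 5 deal with energy estimates and stability. The proof of mixing is completed in Section 6.

### Notation

We write $\|\cdot\|_r$ for the norm of $L^r$, with $\|\cdot\|=\|\cdot\|_2$, and we set $S(I)=L^4(I;L^{12})$. The operator $P_N$ is the orthogonal projection onto the span of $e_1,\dots,e_N$, and $Q_N=I-P_N$. The norm $|\psi|_L$ is the sum of the supremum norm and the Lipschitz constant of $\psi$, and $|\cdot|_L^*$ is the dual norm on measures. If $B$ is a ball, $B/k$ is the concentric ball whose radius is $k$ times smaller.

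## 2. Mixing up to the critical exponent

### 2.1. Existence and uniqueness of solutions

Let $f\in C^1(\mathbb R)$ and $F(u)=\int_0^uf$. We assume that, for some $0<\iota\le1\le\rho\le4$ and $0<\nu_0\le\lambda_1/8$,
$$|f'(u)-f'(v)|\le C(1+|u|+|v|)^{\rho-\iota}|u-v|^\iota,\tag{2.1}$$
$$F(u)\ge-\nu_0u^2-C,\qquad uf(u)-F(u)\ge-\nu_0u^2-C.\tag{2.2}$$
If $\rho=4$, we add the defocusing conditions of [11]:
$$F(u)\ge cu^6-C,\qquad uf(u)-4F(u)\ge-C.\tag{2.3}$$
The bound $|f''(u)|\le C(1+|u|^{\rho-1})$ of [15] implies (2.1), with $\rho$ replaced by $\max(\rho,1)$. For the noise, we fix a positive sequence $(\bar b_j)$ and assume
$$0\le b_j\le\bar b_j,\qquad\sum_j\lambda_j\bar b_j^2<\infty.\tag{2.4}$$

For a small $\alpha>0$ and $y=[u,p]\in\mathcal H$, put
$$|y|^2=\|\nabla u\|^2+\|p+\alpha u\|^2,\qquad\mathcal E(y)=|y|^2+2\int_DF(u)\,dx+C_0,$$
with $C_0$ so large that $\mathcal E(y)\ge1+|y|^2/2$. A solution of (1.1) is always required to satisfy $y_t=[u(t),\partial_tu(t)]\in C(I;\mathcal H)$ and $u\in S(I)$ on compact intervals $I$.

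We use the Strichartz estimate of Blair, Smith and Sogge [4] (see also [11, Proposition 2.2]). If $\partial_tu=p+\zeta$ and $\partial_tp=\Delta u+G$ on an interval $I\ni t_0$ of length at most one, then
$$\sup_I|[u,p]|+\|u\|_{S(I)}\le C\Big(|[u,p](t_0)|+\int_I(\|\nabla\zeta\|+\|G\|)\,dt\Big).\tag{2.5}$$
By Hölder's inequality,
$$\|f(u)\|\le C(1+\|u\|_6\|u\|_{12}^4),\qquad\|f(u)-f(v)\|\le C(1+\|u\|_{12}^4+\|v\|_{12}^4)\|\nabla(u-v)\|.$$
The usual contraction and Gronwall arguments, applied to $[u,\partial_tu-\zeta]$, therefore give the following facts. They hold for any $\zeta\in C(\mathbb R_+;H^1_0)$ with $\zeta(0)=0$, and any additional force $\varphi\in L^1_{loc}(\mathbb R_+;L^2)$.

- There is a unique local solution. It extends as long as its $\mathcal H$ and $S$ norms remain bounded.
- *(Stability.)* Suppose a solution on $[0,1]$ has $\|u\|_{S(0,1)}\le Y$. Perturb $(y_0,\zeta,\varphi)$ by $d\le e^{-C(1+Y^4)}$ in $\mathcal H\times C([0,1];H^1_0)\times L^1(0,1;L^2)$. Then the perturbed solution exists on $[0,1]$, and it differs from the first by at most $e^{C(1+Y^4)}d$ in $C([0,1];\mathcal H)$ and in $S(0,1)$.

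Global existence will follow from the next result.

**Theorem 2.1.** *Assume (2.1)–(2.3). There is $q_0=q_0(D,f)$ with the following property. Let $T\le1$ and $K\ge2$. Let $[u,p]\in C([0,T];\mathcal H)$, with $u\in S(0,T)$, solve*
$$\partial_tu=p+\zeta,\qquad\partial_tp=\Delta u-f(u)+g,$$
*where $\zeta(t)\in H^1_0$ and $\|\nabla u\|+\|p\|+\|\nabla\zeta\|+\|g\|\le K$ on $[0,T]$. Then $\|u\|_{S(0,T)}\le K^{q_0}$.*

**Corollary 2.2.** *There is an absolute constant $C$ such that every solution of $\partial_t^2u-\Delta u+u^5=0$ in $\mathbb R^{1+3}$ with energy $E$ satisfies $\|u\|_{L^4(\mathbb R;L^{12})}\le C(1+E)^C$.*

Indeed, as in [20], it is enough to consider smooth, compactly supported solutions on a finite time interval. The scaling of the equation preserves both sides of the inequality. It turns such a solution into a Dirichlet solution in the unit ball on an interval of length at most one.

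### 2.2. Main result and scheme of its proof

By Proposition 4.1 below, (1.1) defines a Feller Markov process in $\mathcal H$. Let $P_t(y,\cdot)$ be its transition function, and let $\mathfrak P_t$, $\mathfrak P_t^*$ be its semigroups.

**Theorem 2.3.** *Assume (2.1)–(2.4). There is $N$, depending only on $D,\gamma,f,h,(\bar b_j)$, such that if $b_1,\dots,b_N>0$, then (1.1) has a unique stationary measure $\mu$. Moreover, there are $C,c,\kappa>0$ and $\theta\in(0,1]$ such that*
$$|\mathfrak P_t^*\lambda-\mu|_L^*\le C\exp(-ct^\theta)\int_{\mathcal H}e^{\kappa\mathcal E}\,d\lambda,\qquad t\ge0,\tag{2.6}$$
*for every probability measure $\lambda$ on $\mathcal H$. One can take $\theta=1$ in each of the following cases:*

*(a) $\rho\le2$;*

*(b) $\rho<4$ and $\inf_jb_j\exp(j^\varsigma)>0$, where $\varsigma=\varsigma(D,f)>0$ is a small constant.*

*Scheme of the proof.* Given two close initial points, we make the second solution follow the first by a feedback acting on the low modes. On the interval $[k,k+1]$ their distance is multiplied by at most $e^{-a+\eta_k}$, where $a>0$ is fixed. Theorem 2.1 bounds $\eta_k$ by a power of the energy, and asymptotic compactness makes $\eta_k$ small on average. Girsanov's theorem turns the feedback into a coupling. A controllability argument brings any two solutions close enough to start it.

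## 3. Polynomial bound for the Strichartz norm

In this section constants depend only on $D$ and $f$.

If $\rho<4$, then $|f(u)|\le\delta|u|^5+C\delta^{-k}$ for all $\delta\in(0,1)$ and some $k=k(\rho)$. By (2.5),
$$\|u\|_{S(I)}\le C\big(K+|I|\delta^{-k}+\delta K\|u\|_{S(I)}^4\big).$$
Take $\delta=cK^{-4}$. A continuity argument gives $\|u\|_{S(I)}\le CK$ whenever $|I|\le\delta^k$, and Theorem 2.1 follows. From now on $\rho=4$.

### 3.1. Reduction to a concentration estimate

Extend $[u,p]$ to $t\notin[0,T]$ by the free Dirichlet wave equation, setting $\zeta=g=0$ there. Extend all functions by zero outside $D$. Write $z=(t,x)\in\mathbb R^4$, and put
$$V=(F(u)+C)\,\mathbf 1_{(0,T)\times D},$$
where $C$ is such that $V\ge cu^6$ on $(0,T)\times D$. For $\varepsilon\in(0,1)$, define
$$\ell(z)=\inf\Big\{r>0:\int_{B(z,r)}V\ge\varepsilon r\Big\},\qquad\sigma(dz)=\frac{V(z)}{\ell(z)}\,dz.$$
Since $u\in C([0,T];L^6)$, the function $\ell$ has a positive lower bound depending on $u$. Hence $\sigma$ is a finite measure.

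**Proposition 3.1.** *We have $\sigma(\mathbb R^4)\le(K/\varepsilon)^C$.*

*Derivation of Theorem 2.1. Step 1: Concentration radius.* Let $\delta=cK^{-5}$ with $c$ small. For $t\in[0,T]$, let $r(t)\in(0,T]$ be the largest number such that the mean of $|u(t)|$ over any ball of radius $r<r(t)$ is at most $\delta r^{-1/2}$.

Suppose $r(t)<T$. Then the mean exceeds $\delta r^{-1/2}$ on some ball $B(x,r)$ with $r\le\min(2r(t),T)$. Since $\|\partial_tu\|\le CK$, it still exceeds $\delta r^{-1/2}/2$ at all times $s$ with $|s-t|\le c\delta r/K$. For such $s\in(0,T)$, Hölder's inequality gives $\int_{B(x,r)}V(s)\ge c\delta^6$.

With $\varepsilon=c\delta^7/K$, it follows that $\ell(t,x')\le3r$ for all $x'\in B(x,r)$. Thus $\int(V/\ell)(t,x')\,dx'\ge c\delta^6/r(t)$, and Proposition 3.1 yields
$$\int_0^T\frac{dt}{r(t)}\le1+C\delta^{-6}\sigma(\mathbb R^4)\le K^C.\tag{3.1}$$

*Step 2: Bootstrap.* We use Hedberg's argument [10]. Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|\nabla u(t)|$. For almost every $x$ and all $r\le r(t)$, we have $|u|\le\delta r^{-1/2}+Cr\mathcal M$. Optimising in $r$ gives
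$$|u|\le C\delta r(t)^{-1/2}+C\delta^{2/3}\mathcal M^{1/3}.$$
Splitting $D$ according to which term is larger, we obtain
$$\|f(u)\|\le C\big(1+K^3/r(t)+\delta^{2/3}K^{1/3}\|u\|_{12}^4\big).$$
If $\int_Idt/r(t)\le K^{-2}$, then (2.5) and a continuity argument give $\|u\|_{S(I)}\le CK$. By (3.1), $K^C$ such intervals cover $[0,T]$. ∎

### 3.2. Conservation laws and Lorentz frames

Let $\langle\cdot,\cdot\rangle$ be the Minkowski product, with matrix $(\eta_{ab})=\mathrm{diag}(-1,1,1,1)$, which we use to raise indices. Set
$$\xi=(p,\nabla u),\qquad\chi=\partial u-\xi=(\zeta,0),\qquad\mathsf T_{ab}=\xi_a\xi_b-\eta_{ab}\big(\tfrac12\langle\xi,\xi\rangle+V\big).$$
The energy density is $\mathsf e=\mathsf T_{00}=\frac12|\xi|^2+V$. We have $\mathsf T(Y,Z)\ge0$ for future causal vectors $Y,Z$, and $\mathsf T(Y,Z)\ge V$ for future unit timelike ones.

Two facts are checked in Section 7.1. First, $\partial^a\mathsf T_{ab}$ is a vector measure whose total variation $\nu$ has mass at most $CK^6$ on every time slab of width two. Thus, for compactly supported Lipschitz fields $X$,
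$$\Big|\int\mathsf T_{ab}\,\partial^aX^b\Big|\le\int|X|\,d\nu.\tag{3.2}$$
This is the only way in which the boundary enters. Second, with $\omega=|p\zeta|+|ug|+C$,
$$\partial^a(u\xi_a)\ge\langle\xi,\xi\rangle+4V-\omega.\tag{3.3}$$
By the Hölder and Sobolev inequalities, for $r\le1$,
$$\int_{B(z,r)}\omega\le CK^2r^2,\qquad\int_{B(z,r)}(|\chi|^2+u^2)\le CK^2r^3.$$

A *frame* is a system of coordinates $Lz$, where $L$ is a proper orthochronous Lorentz matrix. Note that $\|L^{-1}\|=\|L\|$. We regard $u,V,\omega$ as scalars and $\xi,\chi,\mathsf T$ as tensors. Balls, Euclidean norms, $\partial_t$, $\mathsf e$ and $\nu$ refer to the frame in use. Relations (3.2) and (3.3) hold in every frame. The function $\ell$ and the measure $\sigma$ are always those defined in the original frame.

For a ball $B$ of radius $R$ in the frame $L$, put
$$M_L(B)=\frac1R\int_B\mathsf e+\frac1{R^3}\int_Bu^2+\nu(B).$$
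In the original frame, $M(B)\le m_0:=CK^6$ whenever $R\le1$. Let $m_*=c_0\varepsilon$, where $c_0\in(0,1)$ will be fixed later, and set
$$\Lambda=(m_0/m_*)^3,\qquad m_{**}=m_*^2/m_0,\qquad R_*=m_{**}K^{-2}\Lambda^{-5}.$$
If $\|L\|\le\Lambda$, a ball $B'$ of radius $r\le R_*$ in the frame $L$ lies in an original ball of radius $\Lambda r$. Therefore
$$\frac1r\int_{B'}(\omega+|\chi|^2)\le Cm_{**}\frac r{R_*}.\tag{3.4}$$

We call a triple $(L,B,m)$ *admissible* if $B$ is a ball of radius $R\le R_*$ in the frame $L$ and
$$m_*\le m\le m_0,\qquad\|L\|\le(m_0/m)^3,\qquad M_L(B)\le m.$$
The constants in the next four lemmas do not depend on $c_0$.

### 3.3. Local estimates

**Lemma 3.2.** *In any frame, let $B$ be a ball of radius $R$, let $Y,Z$ be future unit timelike vectors, and let $\Sigma=\{z:|\langle Z,z\rangle-s|\le r\}$. Then*
$$\frac1r\int_{\Sigma\cap B/10}\mathsf T(Y,Z)\le\frac CR\int_B\mathsf T(Y,\partial_t)+C|Y|\,\nu(B).$$

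*Proof.* Centre $B$ at the origin. Take three piecewise affine cut-offs with values in $[0,1]$:

- $\psi_1$ increases from $0$ to $1$ as $\langle Z,z\rangle$ goes from $s-r$ to $s+r$;
- $\psi_2$ decreases from $1$ to $0$ as $t+|x|$ goes from $R/5$ to $R/4$;
- $\psi_3$ increases from $0$ to $1$ as $t$ goes from $-R/4$ to $-R/5$.

The product $\psi_2\psi_3$ is supported in $B$ and equals one on $B/10$. The Minkowski gradient of $\psi_1$ equals $Z/(2r)$ on $\Sigma$, that of $\psi_2$ is future causal, and that of $\psi_3$ is $-\psi_3'\partial_t$. Apply (3.2) to $X=\psi_1\psi_2\psi_3Y$ and drop the nonnegative term coming from $\psi_2$. ∎

We also need a consequence of Poincaré's inequality. Suppose that $r^{-1}\int_{B(z,r)}|\partial u|^2\le A$ for all $r\le R_1$. The means of $u$ over $B(z,r)$ and $B(z,r/2)$ then differ by at most $C(A/r)^{1/2}$. Summing over dyadic scales gives
$$\frac1{r^3}\int_{B(z,r)}u^2\le CA+C\frac r{R_1}\cdot\frac1{R_1^3}\int_{B(z,R_1)}u^2,\qquad r\le R_1.\tag{3.5}$$
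For an admissible triple, Lemma 3.2 with $Y=Z=\partial_t$, together with (3.4) and (3.5), yields
$$\frac1r\int_{B(z,r)}\mathsf e+\frac1{r^3}\int_{B(z,r)}u^2\le Cm,\qquad z\in B/20,\quad r\le R/20.\tag{3.6}$$

**Lemma 3.3.** *There is $C_1$ such that, if $(L,B,m)$ is admissible and $m\le\varepsilon/C_1$, then $\ell\ge R/(20\Lambda)$ on $B/20$.*

*Proof.* Let $z\in B/20$ and $r\le R/(20\Lambda)$. The original ball with centre $z$ and radius $r$ lies in $B/10$. It also lies in a slab $\Sigma$ of half-width $r$, with $Z$ the original time direction. Apply Lemma 3.2 in the frame $L$ with $Y=\partial_t$. Since $\mathsf T(Y,Z)\ge V$, the integral of $V$ over this ball is at most $Cmr$, which is less than $\varepsilon r$ if $C_1$ is large. ∎

In the next two lemmas, $(L,B,m)$ is admissible and the origin of the frame $L$ is placed at an arbitrary point of $B/1000$. Define
$$s=\max(|t|,|x|),\qquad v(z)=\frac{tx}{s^2},\qquad\mathsf n=\mathsf T\big(\partial_t,(1,v)\big).$$
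The field $v$ is homogeneous of degree zero, is Lipschitz away from the origin, and satisfies $|v|\le1$. In particular $\mathsf n\ge V$.

**Lemma 3.4.** *We have $\int_{|z|\le R/40}\mathsf n/|z|\le Cm$.*

*Proof.* Let $\phi\ge0$ be a standard smooth cut-off, equal to one for $r\le|z|\le R/40$ and supported in $r/2\le|z|\le R/20$. By (3.6), all terms below in which $\phi$ is differentiated are $O(m)$, uniformly in $r$. At the end we let $r\to0$.

*Step 1: Outside the cone.* Apply (3.2) to $X=\phi\,(t/s)\,\partial_t$. The expression $\mathsf T_{a0}\,\partial^a(t/s)$ vanishes for $|x|<|t|$ and equals $-\mathsf n/|x|$ for $|x|>|t|$. Hence
$$\int_{|x|>|t|}\phi\,\mathsf n/|x|\le Cm.\tag{3.7}$$

*Step 2: Inside the cone.* Let $J_a=\mathsf T_{ab}z^b+u\xi_a$. The trace of $\mathsf T$ is $-\langle\xi,\xi\rangle-4V$, so (3.3) gives $\partial^aJ_a\ge-\omega-|z|\nu$. Testing against $\phi/s$ and summing (3.4) over dyadic annuli, we get
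$$\int J_a\,\partial^a(\phi/s)\le Cm.\tag{3.8}$$
For $|x|<|t|$ we have $\mathsf T_{ab}z^b\partial^a(1/s)=\mathsf n/|t|$.

For $|x|>|t|$, split the spatial part of $\xi$ into its radial component $\xi_r$ and its angular part $\xi_\perp$. Put
$$A_1=\tfrac12(\xi_0^2+\xi_r^2)+\tfrac t{|x|}\xi_0\xi_r,\qquad A_2=\tfrac12|\xi_\perp|^2+V\ge0.$$
Then $\mathsf n=A_1+A_2$, and $\mathsf T_{ab}z^b\partial^a(1/s)=(A_2-A_1)/|x|\ge-\mathsf n/|x|$.

The remaining part of (3.8) is
$$\int u\xi_a\partial^a(\phi/s)=-\frac12\int u^2\,\Box(\phi/s)-\int u\chi_a\partial^a(\phi/s),\qquad\Box=\Delta-\partial_t^2.$$
Away from the origin,
$$\Box(1/s)=-2|t|^{-3}\mathbf 1_{\{|x|<|t|\}}\le0$$
in the sense of distributions. No term is carried by the cone, because $1/s$ is continuous across it and the cone is characteristic. So the first term on the right is at least $-Cm$.

By (3.4) and (3.6), the annulus $|z|\sim d$ contributes at most $C(m\,m_{**}d/R_*)^{1/2}$ to the second term. These contributions sum to at most $Cm$. Now (3.7) and (3.8) give $\int_{|x|<|t|}\phi\,\mathsf n/|t|\le Cm$. ∎

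The following lemma is the step that lowers the energy.

**Lemma 3.5.** *There is $c_*\in(0,1/2)$ with the following property. Let $d\le R/1000$ and $\tilde A=\{d/2\le|z|\le4d\}$. Suppose that $c\le c_*$, that $c^{1/4}m\ge m_*$, and that*
$$\frac1d\int_{\tilde A}\mathsf n+\nu(\tilde A)\le c^2m.$$
*Then every $z_0$ with $d\le|z_0|\le2d$ is the centre of a ball $B'$ of radius $c^{7/2}d/20$, in some frame $L'$, such that $(L',B',c^{1/4}m)$ is admissible. Moreover, $B'/1000$ contains the ball $B(z_0,10^{-5}c^4d)$ of the frame $L$.*

*Proof.* Let $B_0=B(z_0,cd)\subset\tilde A$ and $v_0=(1-c)v(z_0)$. On $B_0$ we have $|v-v_0|\le Cc$. By (3.6),
$$\frac1{cd}\int_{B_0}\mathsf T\big(\partial_t,(1,v_0)\big)\le\frac1{cd}\int_{B_0}(\mathsf n+Cc\,\mathsf e)\le Ccm.$$
Let $Y=\Gamma(1,v_0)$, where $\Gamma=(1-|v_0|^2)^{-1/2}\le c^{-1/2}$. Let $L'$ be obtained from $L$ by the boost with time direction $Y$. This boost has norm at most $2c^{-1/2}$, so for small $c_*$,
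$$\|L'\|\le c^{-3/4}\|L\|\le\big(m_0/(c^{1/4}m)\big)^3.$$

Denote by $B'(r)$ the ball with centre $z_0$ and radius $r$ in the frame $L'$, and let $R_1=c^{3/2}d/20$. Then $B'(R_1)\subset B_0/10$. The new energy density is $\mathsf e'=\mathsf T(Y,Y)$. Lemma 3.2, applied in the frame $L$ to $B_0$ with $Z=Y$, gives
$$\frac1r\int_{B'(r)}\mathsf e'\le Cc^{-1/2}(cm+c^2m)\le Cc^{1/2}m,\qquad r\le R_1.$$
Since $m_{**}\le c^{1/2}m$, (3.4) shows that $|\partial u|^2$ satisfies the same bound in the new frame.

By (3.6) on $B_0$, we have $R_1^{-3}\int_{B'(R_1)}u^2\le Cc^{-3/2}m$. So (3.5) with $r=c^2R_1$ gives $r^{-3}\int_{B'(r)}u^2\le Cc^{1/2}m$. Finally, the new total variation satisfies $\nu'(B_0)\le2c^{-1/2}\nu(B_0)\le2c^{3/2}m$.

For $B'=B'(c^2R_1)$ we conclude that $M_{L'}(B')\le Cc^{1/2}m\le c^{1/4}m$, provided $c_*$ is small. The last assertion follows from the bound on the norm of the boost. ∎

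### 3.4. Proof of Proposition 3.1

We need a selection lemma, which is proved in Section 7.2.

**Lemma 3.6.** *For each $n$ there is $c(n)>0$ with the following property. Let $\sigma$ be a finite absolutely continuous measure on a ball $B\subset\mathbb R^4$. Then there are $z_*\in B$ and sets $U_1,\dots,U_n\subset B\setminus\{z_*\}$ such that $\sigma(U_i)\ge c(n)\sigma(B)$ and no annulus $\{d\le|z-z_*|<2d\}$ meets two of the $U_i$.*

Fix $c_0=c_*^{1/4}/C_1$. For a large $k$, to be chosen below, put
$$\mathcal S=\sup\ \sigma(B/1000)\,(m_*/m)^k,$$
the supremum being taken over all admissible triples. It is finite because $\sigma$ is finite. Let $(L,B,m)$ be admissible.

*Step 1: Small energy.* If $m\le c_*^{-1/4}m_*=\varepsilon/C_1$, then Lemma 3.3 gives
$$\sigma(B/1000)\le20\Lambda R^{-1}\int_BV\le20\Lambda m_0.$$
From now on we assume that $\underline c:=(m_*/m)^4<c_*$.

*Step 2: Choice of scales.* Apply Lemma 3.6 to $B/1000$ and move the origin to $z_*$. For $j\ge0$ let
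$$d_j=2^{-j}R/1000,\qquad A_j=\{d_j\le|z|<2d_j\},\qquad\tilde A_j=\{d_j/2\le|z|\le4d_j\}.$$
Define $c_j\ge0$ by
$$c_j^2m=\frac1{d_j}\int_{\tilde A_j}\mathsf n+\nu(\tilde A_j).$$
By Lemma 3.4, $\sum_jc_j^2\le C_2$, where $C_2$ does not depend on $n$. Fix $n\ge C_2/c_*^2$. Then, for one of the sets $U_i$, the set $\mathcal J$ of indices $j$ with $A_j\cap U_i\ne\varnothing$ satisfies
$$\sum_{j\in\mathcal J}c_j^2\le c_*^2,\qquad c(n)\,\sigma(B/1000)\le\sum_{j\in\mathcal J}\sigma(A_j).\tag{3.9}$$

*Step 3: Estimate on one annulus.* Let $j\in\mathcal J$. If $c_j\ge\underline c$, apply Lemma 3.5 with $c=c_j$. The annulus $A_j$ is covered by $Cc_j^{-16}$ of the resulting balls $B'/1000$. Hence
$$\sigma(A_j)\le Cc_j^{k/4-16}\,\mathcal S\,(m/m_*)^k.$$

If $c_j<\underline c$, apply Lemma 3.5 with $c=\underline c$, which produces admissible triples $(L',B',m_*)$. By Lemma 3.3, $\ell\ge\underline c^4d_j/(400\Lambda)$ on $A_j$. Since $V\le\mathsf n$,
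$$\sigma(A_j)\le C\Lambda\underline c^{-4}c_j^2m\le C(m_0/m_*)^{19}m_0\,c_j^2.$$

*Step 4: Conclusion.* For $k\ge72$, inserting these bounds into (3.9) and recalling Step 1 gives
$$\mathcal S\le Cc_*^{k/4-16}\mathcal S+C(m_0/m_*)^{19}m_0,$$
with $C$ independent of $k$. Choose $k$ so that the first coefficient is at most $1/2$. Then $\mathcal S\le(K/\varepsilon)^C$.

In the original frame, $[0,T]\times D$ is covered by $CR_*^{-4}$ balls $B/1000$ with $(I,B,m_0)$ admissible. Therefore
$$\sigma(\mathbb R^4)\le CR_*^{-4}(m_0/m_*)^k\mathcal S\le(K/\varepsilon)^C.\qquad∎$$

## 4. Large time estimates of solutions

From here on, constants may depend on $D,\gamma,f,h,(\bar b_j)$. They depend on $(b_j)$ itself only through the numbers $B_n$ of Section 5.2 and the probability in Proposition 5.5, and neither affects the choice of $N$. We set $a=\alpha/2$.

### 4.1. Exponential moments

Let $u$ solve (1.1), and let $p=\partial_tu-\zeta$ and $\tilde y=[u,p]$. Since $f(u)\in L^1_{loc}L^2$, spectral projection justifies the identity
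$$\frac d{dt}\mathcal E(\tilde y)+\alpha\mathcal E(\tilde y)=-\mathcal Q(\tilde y)-2\alpha\int_D(uf(u)-F(u))\,dx+\mathcal L,\tag{4.1}$$
where
$$\mathcal Q(\tilde y)=2\alpha\|\nabla u\|^2+2(\gamma-\alpha)(p+\alpha u,p)-\alpha|\tilde y|^2,$$
$$\mathcal L=\alpha C_0+2(f(u),\zeta)+2(\nabla u,\nabla\zeta)+2\big(p+\alpha u,\,h-(\gamma-\alpha)\zeta\big).$$
For small $\alpha$ we have $\mathcal Q(\tilde y)\ge\frac34\alpha|\tilde y|^2$. The same computation with Itô's formula and (2.2) gives, as in [15],
$$d\mathcal E(y_t)\le(C-\alpha\mathcal E(y_t))\,dt+dM_t,\qquad d\langle M\rangle_t\le C\mathcal E(y_t)\,dt,\tag{4.2}$$
for a continuous local martingale $M$. Let $(\mathcal F_t)$ be the filtration of the noise.

**Proposition 4.1.** *Solutions of (1.1) are almost surely global and form a Feller Markov process. There are $\kappa_0>0$ and $\mathcal F_{k+1}$-measurable variables $X_k\ge1$ such that $\mathbb E(e^{\kappa_0X_k}|\mathcal F_k)\le C$ and, for $k\le t\le k+1$,*
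$$\mathcal E(y_t)\le e^{-a(t-k)}\mathcal E(y_k)+X_k,\qquad\|\nabla(\zeta(t)-\zeta(k))\|^2\le X_k.$$

*Proof.* Take $k=0$ and put $\tilde M_t=\int_0^te^{as}dM_s$. By (4.2), for $t\le1$ within the lifespan,
$$e^{at}\mathcal E(y_t)\le\mathcal E(y_0)+C+\tilde M_t-c\langle\tilde M\rangle_t.$$
The supremum of $\tilde M-c\langle\tilde M\rangle$ exceeds $r$ with probability at most $e^{-2cr}$. By Fernique's theorem, $\sup_{t\le1}\|\nabla\zeta\|^2$ also has an exponential moment. Let $X_0$ be the sum of these two suprema and a large constant.

The energy thus stays bounded. Theorem 2.1, with $g=h-\gamma\partial_tu$, excludes blow-up. Uniqueness and stability give the Markov and Feller properties. ∎

Put $E_k=\mathcal E(y_k)+X_k$. By Proposition 4.1 and Theorem 2.1,
$$E_k\le e^{-ak}\mathcal E(y_0)+C\sum_{j\le k}e^{-a(k-j)}X_j,\qquad\|u\|_{S(k,k+1)}\le CE_k^{q_0}.\tag{4.3}$$
Fix a small $\kappa>0$ and let $W=e^{\kappa\mathcal E}$. Successive conditioning and Jensen's inequality give
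$$\mathbb E_ye^{2\kappa E_k}\le CW(y)^{2e^{-ak}}.\tag{4.4}$$
For any convex increasing function $\Phi$ with $\Phi(0)=0$, Jensen's inequality also gives
$$\sum_{k\le n}\Phi(E_k)\le C\Phi(C\mathcal E(y_0))+C\sum_{j\le n}\Phi(CX_j),\tag{4.5}$$
with $C$ independent of $\Phi$.

### 4.2. Asymptotic compactness

**Lemma 4.2.** *Let $R,R',T>0$, and let $\mathcal K\subset C([0,T];H^1_0)$ be compact. Consider all solutions with $\mathcal E(y_0)\le R$, $\zeta\in\mathcal K$ and $\sup_{t\le T}|y_t|\le R'$. Their values $y_T$ can be covered by finitely many balls of radius $3R^{1/2}e^{-aT}$.*

*Proof.* We use the energy method of [2]. Take a sequence of such solutions. By Theorem 2.1, $u^n$ is bounded in $S(0,T)$. Along a subsequence, $\zeta^n\to\zeta$ in $\mathcal K$, $\tilde y^n_t\rightharpoonup\tilde y_t$ for each $t$, and $u^n\to u$ in $C([0,T];L^2)$ and almost everywhere. Then $f(u^n)\rightharpoonup f(u)$ in $L^{6/5}((0,T)\times D)$. The limit $u$ lies in $S(0,T)$, so it is a solution and satisfies (4.1).

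Integrate (4.1) against $e^{-\alpha(T-t)}$. The term containing $\mathcal L$ converges. The other two terms on the right are upper semicontinuous, by $\mathcal Q\ge0$, (2.2) and Fatou's lemma. Hence
$$\limsup_n\mathcal E(\tilde y^n_T)\le\mathcal E(\tilde y_T)+Re^{-\alpha T}.$$
Fatou's lemma for $F$ and weak convergence now give $\limsup|y^n_T-y_T|^2\le Re^{-\alpha T}$. So the set in question contains no infinite sequence with mutual distances at least $3R^{1/2}e^{-aT}$. ∎

For $\zeta=0$, (4.1) gives $\mathcal E(y_t)\le e^{-\alpha t}\mathcal E(y_0)+C$. Together with Lemma 4.2, this shows that the flow without noise is dissipative and asymptotically compact. It therefore has a compact invariant set $\mathcal A$ that attracts all bounded sets, as was already known from [11].

## 5. Stability of solutions

### 5.1. The Foiaş–Prodi estimate

Let $G(u,w)=\int_0^1f'(u+sw)\,ds$, regarded as a multiplication operator. For $u\in S(0,1)$ and $0\le\delta\le1$, define
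$$\eta_N^\delta(u)=\sup_w\int_0^1\|Q_NG(u,w)\|_{H^1_0\to L^2}\,dt.$$
The supremum is over all $w$ with $\|w\|_{S(0,1)}\le\delta$ and $\sup_t\|\nabla w\|\le\delta$. This function is lower semicontinuous in $u$ and non-increasing in $N$.

**Lemma 5.1.** *Let $u,u'\in S(0,1)$ have norms at most $Y$, and let $H=\sup_t\|\nabla u\|$.*

1. *We have $\eta_N^\delta(u)\le C(1+Y)^4$. If $\rho\le2$, then also $\eta_N^\delta(u)\le C(1+H^2)$.*
2. *We have $\eta_N^\delta(u)\le\eta_N^0(u')+C(1+Y)^4(\|u-u'\|_{S(0,1)}+\delta)^\iota$, and $\eta_N^0(u')\to0$ as $N\to\infty$.*
3. *If $\rho<4$, then $\eta_N^\delta(u)\le CN^{-s_0}(1+Y)^4(1+H)$ for some $s_0=s_0(\rho,\iota)>0$.*

*Proof.* The inequalities in the first two assertions follow from $\|G\|_{H^1_0\to L^2}\le C\|G\|_3$, (2.1) and Hölder's inequality. Multiplication by an $L^3$ function is a compact operator from $H^1_0$ to $L^2$, since it is a norm limit of multiplications by bounded functions. Hence $\eta_N^0(u')\to0$ by dominated convergence. The third assertion is proved in Section 7.3. ∎

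Given a solution $u$ of (1.1), consider, as in [15], the intermediate process $v$. It solves (1.1) with the same $\zeta$ and with the additional force
$$\varphi=P_N(f(v)-f(u)).\tag{5.1}$$
Put $w=v-u$ and $\mathbf w=[w,\partial_tw]$.

**Proposition 5.2.** *Let $\eta=\eta_N^\delta(u)$. There is $C_3$ such that, if $C_3e^{2\eta}|\mathbf w(0)|<\delta$, then $v$ exists on $[0,1]$, the norms $\|w\|_{S(0,1)}$ and $\sup_t|\mathbf w|$ are less than $\delta$, and*
$$|\mathbf w(t)|\le e^{-at+\eta}|\mathbf w(0)|,\qquad0\le t\le1.$$

*Proof.* We have $\partial_t^2w+\gamma\partial_tw-\Delta w+Q_N(G(u,w)w)=0$. Hence
$$\frac d{dt}|\mathbf w|\le\big(-a+\|Q_NG(u,w)\|_{H^1_0\to L^2}\big)|\mathbf w|.$$
This gives the stated bound on any interval $[0,t]$ on which the two norms of $w$ do not exceed $\delta$. On such an interval, (2.5) bounds both norms by $C(1+\eta)e^\eta|\mathbf w(0)|<\delta$. A continuity argument completes the proof. ∎

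### 5.2. Coupling of close solutions

Fix $\delta\in(0,1]$ and a deterministic sequence $(N_k)$ such that $b_j>0$ for $j\le N_k$. For the solution issued from $y$, put
$$\eta_k=\eta_{N_k}^\delta(u(k+\cdot)),\qquad S_n=\sum_{k<n}\eta_k,\qquad B_n=1+\lambda_{N_n}^{1/2}\max_{j\le N_n}b_j^{-1},$$
$$\Theta=\sup_{n\ge0}\Big(2S_{n+1}-\frac{an}2+\log(B_nE_n^2)\Big).$$
With $q=4q_0+1$, Lemma 5.1 and (4.3) give
$$\eta_k\le CE_k^q,\qquad\text{and}\qquad\eta_k\le CN_k^{-s_0}E_k^q\quad\text{if }\rho<4.\tag{5.2}$$

**Proposition 5.3.** *Let $r\ge r_0(\delta)$, $|y-y'|\le e^{-2r}$ and $n\in\mathbb N$. On an extension of the probability space there is a variable $y_n'$ with law $P_n(y',\cdot)$ such that*
$$\mathbb P\big(\Theta\le r,\ |y_n-y_n'|>e^{S_n-an}|y-y'|\big)\le Ce^{-r}.$$

*Proof.* Start $v$ from $y'$, and use the feedback (5.1) with $N=N_k$ on $[k,k+1)$. On the event $\{\Theta\le r\}$ we have
$$C_3e^{2\eta_k}e^{S_k-ak}|y-y'|\le C_3e^{-r}<\delta.$$
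So Proposition 5.2 applies inductively and gives $|\mathbf w(k)|\le e^{S_k-ak}|y-y'|$ for all $k$.

Write $\|\varphi\|_b^2=\sum_jb_j^{-2}(\varphi,e_j)^2$. On the same event, for $t\in[k,k+1)$,
$$\|\varphi\|_b\le B_k\|G(u,w)w\|_{H^{-1}}\le CB_kE_k^2|\mathbf w(t)|\le Ce^{-r-ak/2}.$$
Thus $\int_0^\infty\|\varphi\|_b^2\,dt<C_4e^{-2r}$ on $\{\Theta\le r\}$.

Now switch the feedback off at the first time $\tau$ at which $\int_0^t\|\varphi\|_b^2$ reaches $C_4e^{-2r}$, or one of the two norms of $w$ on the current unit interval reaches $\delta$. Then $\tau=\infty$ on $\{\Theta\le r\}$, and $v$ solves (1.1) with the noise $\zeta+\int_0^{t\wedge\tau}\varphi$.

By Girsanov's theorem, the relative entropy of the law of this noise with respect to that of $\zeta$ is at most $C_4e^{-2r}/2$. By Pinsker's inequality, the law of $[v(n),\partial_tv(n)]$ is within $Ce^{-r}$ of $P_n(y',\cdot)$ in total variation. We obtain $y_n'$ from a maximal coupling of these two laws. ∎

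### 5.3. Controlling the growth in the mean

**Proposition 5.4.** *For every $\varepsilon>0$ there are $T,N_*\in\mathbb N$ and $\delta\in(0,1]$ such that, if $N_k\equiv N\ge N_*$, then*
$$\mathbb E_y\eta_T\le\varepsilon\,\mathcal E(y)^{2q}\qquad\text{for all }y\in\mathcal H.$$

*Proof.* By (4.3) and (5.2), $\mathbb E_y\eta_T^2\le C\mathcal E(y)^{2q}$, uniformly in $T,N,\delta$. This settles the case $\mathcal E(y)\ge R$ for a large $R=R(\varepsilon)$. For $\mathcal E(y)\le R$ it is enough, by the Cauchy–Schwarz inequality, to make $\mathbb P_y(\eta_T>\varepsilon/2)$ smaller than a prescribed $\varepsilon'>0$. We make the following choices, in this order.

1. Choose $R_1$ such that $\mathbb P_y(E_T>R_1)\le\varepsilon'/2$ for all $T$. Put $Y=CR_1^{q_0}$, as in (4.3).
2. Choose $\delta$ such that $C(1+Y)^4(2\delta)^\iota\le\varepsilon/4$, with $C$ from Lemma 5.1(2).
3. Choose $T$ such that $R^{1/2}e^{-aT}$ is much smaller than $\delta e^{-C(1+Y^4)}$.
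4. Choose $R'$ and a compact set $\mathcal K\subset C([0,T+1];H^1_0)$ such that $\zeta\in\mathcal K$ and $\sup_{t\le T}|y_t|\le R'$ with probability at least $1-\varepsilon'/2$. By (2.4), this can be done independently of $(b_j)$.

Consider all solutions satisfying these conditions and $\|u\|_{S(T,T+1)}\le Y$. By Lemma 4.2 and stability, the corresponding functions $u(T+\cdot)$ are covered by finitely many sets of diameter at most $\delta$ in $S(0,1)$. Pick one function $u'$ in each set, and take $N_*$ so large that $\eta^0_{N_*}(u')\le\varepsilon/4$ for all of them. Lemma 5.1(2) then gives $\eta_T\le\varepsilon/2$. ∎

### 5.4. Hitting a small ball

**Proposition 5.5.** *There is $N$ such that, if $b_1,\dots,b_N>0$, the following holds. For any $R,d>0$ and any sufficiently large integer $n$, there is $\hat y\in\mathcal A$ with*
$$\inf_{\mathcal E(y)\le R}P_n\big(y,B(\hat y,d)\big)>0.$$

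*Proof. Step 1: Local stabilisation.* Fix a trajectory $\bar y_t=[\bar u,\partial_t\bar u]$ of the flow without noise that lies in $\mathcal A$. The functions $\bar u(k+\cdot)$ form a precompact subset of $S(0,1)$. By Lemma 5.1(2), $\eta_{N_1}^\delta\le a/2$ on this set for suitable $N_1$ and $\delta$. By Proposition 5.2, there is $d_1>0$ such that the feedback (5.1), with $u=\bar u$ and $N=N_1$, steers every point of $B(\bar y_0,d_1)$ to within $d_1e^{-ak/2}$ of $\bar y_k$ at time $k$.

*Step 2: Approximate controllability.* Let $y\in\mathcal A$. Using a smooth cut-off in time, interpolate between the free wave equal to $y$ at $t=0$ and the free wave equal to $\bar y_0$ at $t=1$. The resulting function solves (1.1) with $\zeta=0$ and some additional force in $L^1(0,1;L^2)$.

Approximate this force by a continuous one involving finitely many modes. By stability, the new force steers a neighbourhood of $y$ into $B(\bar y_0,d_1)$. Since $\mathcal A$ is compact, finitely many such forces serve a whole neighbourhood $\mathcal O$ of $\mathcal A$. Let $N\ge N_1$ be such that they all take values in $P_NL^2$.

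*Step 3: Conclusion.* If $\mathcal E(y)\le R$, the flow without force is in $\mathcal O$ at an integer time $n_1(R)$. We then apply Step 2, followed by Step 1. For large $n$, this brings the solution to within $d/2$ of $\hat y=\bar y_{n-n_1-1}$ at time $n$.

The controlled solutions are uniformly bounded in $S(0,n)$, and the controls are uniformly bounded in $L^\infty(0,n;P_NL^2)$. Their primitives thus form a precompact subset of the support of $\zeta$ in $C([0,n];H^1_0)$. For any $\varepsilon>0$, the probability that $\zeta$ is $\varepsilon$-close to a given one of these primitives is therefore bounded below. Stability completes the proof. ∎

## 6. Proof of Theorem 2.3

It suffices to show that, for $|\psi|_L\le1$,
$$|\mathfrak P_t\psi(y)-\mathfrak P_t\psi(y')|\le Ce^{-ct^\theta}(W(y)+W(y')).\tag{6.1}$$
Indeed, (4.4) gives $\sup_s\mathfrak P_sW\le CW$. Integrating (6.1) in $y'$ against $P_s(y,\cdot)$ shows that $P_t(y,\cdot)$ is Cauchy for $|\cdot|_L^*$, at the stated rate. Its limit $\mu$ does not depend on $y$ and is stationary by the Feller property. Inequality (2.6) follows by integration in $y$, and uniqueness follows by dominated convergence.

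Throughout this section, $N$ is at least as large as in Proposition 5.5.

### 6.1. The general case

*Step 1: Tail of $\Theta$.* Apply Proposition 5.4 with a small $\varepsilon$, to be fixed shortly, and take $N_k\equiv N\ge N_*$. Put $\theta_1=1/(16q)$. Let $n$ be large and let $\mathcal E(y)\le n^{\theta_1}$.

By (4.4), outside an event of probability $Ce^{-n^{\theta_1}}$ we have $E_k\le n^{2\theta_1}$ for all $k\le n$. Then $X_k^{2q}$ and $\eta_k$ are at most $n^{1/4}$. Apply Azuma's inequality to these variables truncated at $n^{1/4}$. For $\eta_k$, which is $\mathcal F_{k+1}$-measurable, treat each residue class of $k$ modulo $T+1$ separately. Outside a further event of probability $Ce^{-c\sqrt n}$, we obtain
$$\sum_{k\le n}X_k^{2q}\le Cn,\qquad\sum_{k=T}^n\eta_k\le\varepsilon n+\sum_{k=T}^n\mathbb E(\eta_k|\mathcal F_{k-T}).$$
By the Markov property, Proposition 5.4 and (4.5), the last right-hand side is at most
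$$\varepsilon n+\varepsilon\sum_{k\le n}E_k^{2q}\le C_5\varepsilon n,$$
where $C_5$ does not depend on $\varepsilon$. Fix $\varepsilon=a/(8C_5)$. For large $n$, with probability at least $1-Ce^{-n^{\theta_1}}$,
$$2S_{n+1}+\log\big(B_0\max_{k\le n}E_k^2\big)\le an/2.$$
If this holds for all $n\ge\sqrt r$ and $r$ is large, then $\Theta\le r$. With $\theta_2=\theta_1/3$, we conclude that $\mathbb P_y(\Theta>r)\le Ce^{-r^{\theta_2}}$ for $y\in\mathcal B_r:=\{\mathcal E\le r^{\theta_2}\}$.

On $\{\Theta\le r\}$ we have $2S_n\le r+an/2$. So Proposition 5.3 gives, for large $r$ and every $n$, a coupling with
$$\mathbb P\big(|y_n-y_n'|>e^{-an/2}\big)\le Ce^{-r^{\theta_2}}\qquad\text{whenever }y\in\mathcal B_r,\ |y-y'|\le e^{-2r}.\tag{6.2}$$

*Step 2: Iteration.* Let $r$ be large, and write $\varepsilon_r$ for quantities bounded by $Ce^{-cr^{\theta_2}}$. Put $\psi_n=\mathfrak P_n\psi$, and let $\Delta_n$ be the oscillation of $\psi_n$ on $\mathcal B_r$. By (4.4), $P_t(y,\mathcal B_r^c)\le\varepsilon_r$ for $y\in\mathcal B_r$ and $t\ge1$. In particular, $\Delta_{n+m}\le\Delta_n+\varepsilon_r$.

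Fix $r_1$ and $d$, independent of $r$, such that (6.2) with parameter $r_1$ applies to any two points of a ball of radius $d$ centred in $\mathcal A$, with right-hand side at most $1/2$. Let $y,y'$ be two such points, and let $m=\lceil4r/a\rceil$ and $n\ge r$.

With probability at least $1/2$, the coupled points at time $m$ are within $e^{-2r}$ of each other. If this happens and $y_m\in\mathcal B_r$, then (6.2) gives $|\psi_n(y_m)-\psi_n(y_m')|\le\varepsilon_r$. Therefore
$$|\psi_{n+m}(y)-\psi_{n+m}(y')|\le\Delta_n/2+\varepsilon_r.$$

Now let $y,y'\in\mathcal B_r$ be arbitrary, and run two independent solutions from them. By (4.3) and Proposition 5.5, at a time $m'\le C\log r$ both lie in the same ball of the above kind with probability at least $p>0$, where $p$ does not depend on $r$. Hence
$$\Delta_{n+m+m'}\le(1-p/2)\Delta_n+\varepsilon_r.$$
After $\lceil r\rceil$ iterations, $\Delta_n\le\varepsilon_r$ for some $n\le Cr^2$.

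It follows that the left-hand side of (6.1) is at most $\varepsilon_r$ for $t\ge Cr^2+1$ and $y,y'\in\mathcal B_r$. If one of the points is outside $\mathcal B_r$, then $W(y)+W(y')\ge e^{\kappa r^{\theta_2}}$. Taking $r=c\sqrt t$ proves (6.1) with $\theta=\theta_2/2$.

### 6.2. The exponential rate

*Step 1: Exponential tails.* Take $\delta=1$. We claim that there is $s\in(0,1]$ with the following property. For every $y$ and every large $r$, one can choose $(N_k)$ and an event $\Omega\subset\{\Theta\le r\}$ such that, for all $n$,
$$\mathbb P_y(\Omega^c)\le CW(y)e^{-sr},\qquad\mathbb E_y\big(\mathbf 1_\Omega e^{s(S_n-an/2)}\big)\le CW(y).\tag{6.3}$$

In case (a), take $N_k\equiv N$. Given $R$, use (5.2) when $E_k\le2R$ and Lemma 5.1(1) otherwise. For $N\ge N(R)$, this gives
$$\eta_k\le a/16+C(E_k-R)_+.$$
Also $\log(B_nE_n^2)\le C'+(E_n-R)_+$. By (4.5),
$$\Theta\le C'+C\mathcal E(y)+\sup_n\Big(C\sum_{j\le n}(CX_j-R)_+-\frac{3an}8\Big),$$
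where $C'$ depends on $R$ and $B_0$, but $C$ does not. Choose $s$ with $sC\le\kappa$ and $sC^2\le\kappa_0/2$. Then choose $R$ so large that
$$\mathbb E\big(e^{sC(CX_j-R)_+}\,\big|\,\mathcal F_j\big)\le e^{sa/8}.$$
Summing over $n$ gives $\mathbb E_ye^{s\Theta}\le CW(y)$. Since $S_n-an/2\le\Theta$, (6.3) holds with $\Omega=\{\Theta\le r\}$.

In case (b), take
$$N_k=\big\lceil(r+k)^{(q+1)/s_0}\big\rceil,\qquad\varsigma=\frac{s_0}{2(q+1)},\qquad\Omega=\{E_k\le r+k\text{ for all }k\}.$$
The first inequality in (6.3) follows from (4.4). On $\Omega$, (5.2) gives $\eta_k\le a/16$ for large $r$, and the assumption on $(b_j)$ gives $\log(B_kE_k^2)\le C(r+k)^{1/2}$. Hence $\Theta\le r$ and $S_n\le an/16$ on $\Omega$. This proves the claim.

*Step 2: Contraction.* For a small $\delta_1>0$, put
$$\mathsf d(y,y')=\min\big(1,\ \delta_1^{-1}W(y)|y-y'|^{s/2}\big).$$
If $0<\mathsf d(y,y')<1$, define $r$ by $|y-y'|=e^{-2r}$. Then $r$ is large. Proposition 5.3 and (6.3) give
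$$\mathbb E\,\mathsf d(y_n,y_n')\le CW(y)|y-y'|^{s/2}+\delta_1^{-1}|y-y'|^{s/2}\,\mathbb E\big(\mathbf 1_\Omega W(y_n)e^{s(S_n-an)/2}\big).$$
By the Cauchy–Schwarz inequality, (4.4) and (6.3), the last expectation is at most $Ce^{-san/4}W(y)$ for large $n$. We can therefore fix $\delta_1$ and $n_0$ such that
$$\mathbb E\,\mathsf d(y_n,y_n')\le\tfrac14\mathsf d(y,y')\qquad\text{if }\mathsf d(y,y')<1\text{ and }n\ge n_0.\tag{6.4}$$

*Step 3: The weak Harris argument.* We follow [9]. By (4.4), after increasing $n_0$, we have $\mathfrak P_nW\le W/4+K_0$ for all $n\ge n_0$ and some constant $K_0$. Write $\mathcal W=W(y)+W(y')$.

Proposition 5.5, applied to two independent solutions, gives $n\ge n_0$ and $p>0$ such that $\mathbb E\,\mathsf d(y_n,y_n')\le1-p$ whenever $\mathcal W<8K_0$. Fix this $n$, and let $\mathsf D=(\mathsf d\,(1+\beta\mathcal W))^{1/2}$.

By the Cauchy–Schwarz inequality, every pair $(y,y')$ admits a coupling for which $(\mathbb E\,\mathsf D(y_n,y_n'))^2$ is at most $\mathsf D(y,y')^2$ times the following factor:

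- $\frac14(1+2\beta K_0)$ if $\mathsf d<1$, by (6.4);
- $(1+4\beta K_0)/(1+8\beta K_0)$ if $\mathsf d=1$ and $\mathcal W\ge8K_0$;
- $(1-p)(1+4\beta K_0)$ if $\mathsf d=1$ and $\mathcal W<8K_0$.

For small $\beta>0$, all three factors are less than one. So $\mathfrak P_n$ is a strict contraction for the seminorm $\sup_{y\ne y'}|\psi(y)-\psi(y')|/\mathsf D(y,y')$. This seminorm is at most $2$ when $|\psi|_L\le1$, and $\mathsf D\le C\mathcal W$. We obtain (6.1) with $\theta=1$ at all multiples of $n$. The bound $\mathfrak P_tW\le CW$ extends it to all times. ∎

## 7. Appendix

### 7.1. Proof of (3.2) and (3.3)

Let $\mathsf T^0$ be the tensor $\mathsf T$ without the term $V$. Consider first a solution of $\partial_tu=p+\zeta$, $\partial_tp=\Delta u+G$ involving finitely many eigenfunctions, extended by zero outside $D$. A direct computation gives
$$\partial^a\mathsf T^0_{a0}=-pG-\nabla u\cdot\nabla\zeta,\qquad\partial^a\mathsf T^0_{aj}=-G\,\partial_ju-p\,\partial_j\zeta-\tfrac12n_j|\partial_nu|^2\,dS\,dt,$$
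where $j=1,2,3$, $n$ is the outer normal, and $dS$ is the surface measure on $\partial D$.

Apply this to the spectral projections of our solution, for which $G=(g-f(u))\mathbf 1_{(0,T)}\in L^1L^2$. All terms other than the boundary one converge in $L^1_{loc}$.

By the chain rule, $\partial V$ equals $f(u)\partial u$ on $(0,T)\times D$, plus a measure of mass at most $CK^6$ on the boundary of that cylinder. In the divergence of $\mathsf T=\mathsf T^0-\eta V$, the terms $pf(u)$ and $f(u)\partial_ju$ therefore cancel. The remaining interior terms are
$$-pg-\nabla u\cdot\nabla\zeta-f(u)\zeta\qquad\text{and}\qquad-g\,\partial_ju-p\,\partial_j\zeta,$$
and they are bounded by $CK^6$ in $L^\infty L^1$.

Now test against a smooth extension of $n$, multiplied by a cut-off in time. This shows that, in the limit, the positive measures $|\partial_nu|^2\,dS\,dt$ have mass at most $CK^6$ on each slab of width two. Passing to a weak limit proves (3.2) and the stated bound on $\nu$.

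Since $u$ vanishes on $\partial D$ and $[u,p]$ is continuous in time, there are no surface terms in the identity
$$\partial^a(u\xi_a)=\langle\xi,\xi\rangle+uf(u)\mathbf 1_{(0,T)}-p\zeta-ug.$$
The second condition in (2.3) now gives (3.3).

### 7.2. Proof of Lemma 3.6

We may assume that $\sigma\ne0$. Let $\sigma_0=\sigma$, and write $|\sigma_i|$ for the total mass of $\sigma_i$. Given $\sigma_{i-1}$, choose $r_i$ such that
$$\sup_z\sigma_{i-1}(B(z,r_i))=\tfrac12|\sigma_{i-1}|.$$
This is possible by absolute continuity. Covering a nearly extremal ball by smaller ones, we find a ball $B_i$ of radius $r_i/100$ with $\sigma_{i-1}(B_i)\ge c|\sigma_{i-1}|$. Let $\sigma_i$ be the restriction of $\sigma_{i-1}$ to $B_i$.

The set $B\cap B_1\cap\dots\cap B_n$ has positive measure. Pick $z_*$ in it, and put
$$U_i=(B\cap B_1\cap\dots\cap B_{i-1})\setminus B(z_*,r_i).$$
Then $\sigma(U_i)\ge\frac12|\sigma_{i-1}|\ge\frac12c^n\sigma(B)$. Points of $U_i$ are at distance at least $r_i$ from $z_*$. For $k>i$, points of $U_k$ lie in $B_i$, so they are at distance at most $r_i/50$ from $z_*$. No annulus of ratio two can meet both sets. ∎

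### 7.3. Proof of Lemma 5.1(3)

Fix $t$, and let $\phi\in H^1_0$ satisfy $\|\nabla\phi\|=1$. Extend $u,w,\phi$ by zero, and put $g=G(u,w)\phi$ and $A=1+\|u\|_{12}+\|w\|_{12}$. For $k\in\mathbb R^3$ with $|k|\le1$, we have $\|v(\cdot+k)-v\|\le|k|\|\nabla v\|$ for $v=u,w,\phi$. Together with (2.1) and Hölder's inequality, this gives
$$\|g(\cdot+k)-g\|_1\le C|k|^\iota A^4(1+H),\qquad\|g\|_r\le CA^4,$$
where $1/r=\rho/12+1/6<1/2$. Interpolating between $L^1$ and $L^r$, we get
$$\|g(\cdot+k)-g\|\le C|k|^{2s}A^4(1+H)$$
for some $s\in(0,1/2)$. Hence $\|g\|_{H^s}\le CA^4(1+H)$.

For $s<1/2$, the space $H^s(D)$ is the domain of $(-\Delta)^{s/2}$. So $\|Q_Ng\|\le C\lambda_N^{-s/2}A^4(1+H)$. It remains to integrate in $t$ and use $\lambda_N\ge cN^{2/3}$. ∎
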